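\documentclass[11pt]{article}
\usepackage{amssymb, amsmath, amsthm}
\usepackage[top=1in, bottom=1in, left=1.2in, right=1.2in]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\br}{\bar\rho}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{Nonlinear instability and the turning point principle\\ for gaseous stars}
\author{Claude}
\date{Autonomous unpublished manuscript}
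\maketitle

\begin{abstract}
We prove that a non-rotating star of the Euler-Poisson system with a general smooth pressure law is nonlinearly unstable if it has a growing mode, or if the total mass fails to increase through its central density. The existence of solutions is not assumed, and the result covers every extremum of the mass, where there may be no growing mode. For analytic pressure laws the criterion is sharp. We also show that exactly two orbits emanate from a Lane-Emden star with $6/5<\gamma<4/3$.
\end{abstract}

{\renewcommand{\thefootnote}{}
\footnotetext{2020 \textit{Mathematics Subject Classification.} 35Q85, 35B35, 35L80, 76N10}
\footnotetext{Keywords. Euler-Poisson equations, Lane-Emden stars, Turning point principle, Physical vacuum, Ancient solutions, Nash-Moser iteration}}

\section{Introduction}

The density $\rho$, the velocity $\mathbf u$ and the gravitational potential $\Phi$ of a Newtonian gaseous star obey the compressible Euler-Poisson system on $\mathbb R^3$:
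\begin{equation}\label{EP}
\begin{split}
\partial_t\rho+\nabla\!\cdot\!(\rho\mathbf u)&=0,\\
\rho(\partial_t\mathbf u+\mathbf u\!\cdot\!\nabla\mathbf u)+\nabla P(\rho)&=-\rho\nabla\Phi,\\
\Delta\Phi&=4\pi\rho .
\end{split}
\end{equation}
We allow a general pressure law. Our standing assumptions are that $P\in C^\infty(0,\infty)$, $P'>0$, $P(0+)=0$, and
\begin{equation}\label{P}
\liminf_{s\to0}\frac{sP'(s)}{P(s)}>1,\qquad |s^kP^{(k)}(s)|\le C_kP(s)\quad(0<s\le1,\ k\ge1).
\end{equation}
They hold for the polytropes $P=K\rho^\gamma$ with $\gamma>1$, for finite sums of these, and for the white dwarf law of Chandrasekhar \cite{Ch}.

By a \emph{star} we mean a radial static solution $\br$ of finite radius $R$:
\begin{equation}\label{static}
\frac{d}{dr}P(\br)=-\frac{\br\,\bar m}{r^2},\qquad \bar m(r)=4\pi\int_0^r\br\,y^2dy .
\end{equation}
A star is determined by its central density $\mu=\br(0)$, and we write $M(\mu)$ for its mass. For polytropes with $\gamma>6/5$ these are the Lane-Emden stars, and $M(\mu)$ is a constant times $\mu^{(3\gamma-4)/2}$. The turning point principle of astrophysics asserts that stability is gained or lost at the extrema of $M$.

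The linear theory is well understood. S.-S. Lin \cite{Lin} showed that Lane-Emden stars are linearly stable for $\gamma>4/3$ and unstable for $\gamma<4/3$. For general pressure laws, Z. Lin and Zeng \cite{LZ} proved that the number $n^u(\mu)$ of growing modes is determined by the mass-radius curve and changes only at extrema of $M$. They also showed that $n^u=1$ for polytropes with $6/5<\gamma<4/3$. Conditional nonlinear stability was proved by Rein \cite{Rein} for polytropes with $\gamma>4/3$. Lin, Wang and Zhu \cite{LWZ} extended it to general pressure laws, for stars with $n^u=0$ away from the critical points of $M$.

For polytropes, nonlinear instability is due to Jang, who treated $\gamma=6/5$ in \cite{J0} and $6/5<\gamma<4/3$ in \cite{J}. The case $\gamma=4/3$ is also unstable \cite{GW,DLYY}. Cheng, Cheng and Lin \cite{CCL} found expanding weak solutions arbitrarily close to the unstable Lane-Emden stars. For general pressure laws the viscous problem is treated in \cite{CLW}. In the inviscid case the best result known to us is that of Lin and Wu \cite{LW}. They assume $n^u(\mu)>0$ and $M'(\mu)\neq0$, and they show that two large classes of small perturbations escape, \emph{provided} that a regular solution exists up to the escape time. They remove this proviso for polytropes, where the local theory of \cite{GL,LXZ} is available.

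Two questions are thus left open. Does a growing mode produce actual escaping solutions for a general pressure law? And what happens at the turning points themselves? The second question concerns in particular the heaviest star of a stable branch, which has no growing mode. We answer both. In the next section we pass to Lagrangian coordinates and state the results.

\section{Lagrangian formulation and Main result}

We write $A\lesssim B$ for $A\le CB$, and $A\approx B$ if $A\lesssim B\lesssim A$. Constants may depend on the star, which is fixed from now on.

\subsection{Stars and the physical vacuum}

Let $x\in(0,R)$ be the radial variable of the star, and put
\[
\bar P=P(\br),\qquad g=\bar m/x^3,\qquad \Gamma=\br P'(\br)/\bar P .
\]
By \eqref{P}, the enthalpy $\fh(s)=\int_0^sP'(y)y^{-1}dy$ is finite and comparable to $P(s)/s$ for $s\le\mu$. Equation \eqref{static} reads $\fh(\br)_x=-xg$. Therefore
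\begin{equation}\label{vac}
g\approx1,\qquad\Gamma\approx1,\qquad \frac{\bar P}{\br}\approx R-x,\qquad-\frac{\br_x}{\br}=\frac{xg\br}{\Gamma\bar P}\approx\frac{x}{R-x}.
\end{equation}
So the boundary is a physical vacuum, and $\br$ is decreasing and bounded below by a multiple of a power of $R-x$.

The function $M$ is defined and smooth near $\mu$, and it is real analytic if $P$ is real analytic on $(0,\infty)$. Indeed, on $[0,r_1]$ with $r_1<R$ the solution of \eqref{static} depends smoothly (analytically) on $\mu$. Beyond $r_1$ we use $\fh$ as the independent variable:
\begin{equation}\label{hODE}
\frac{dr}{d\fh}=-\frac{r^2}{\bar m},\qquad\frac{d\bar m}{d\fh}=-\frac{4\pi\rho(\fh)r^4}{\bar m}.
\end{equation}
The right-hand sides are analytic in $(r,\bar m)$ and continuous in $\fh$ down to $\fh=0$.

\subsection{The system in Lagrangian coordinates}

We consider spherically symmetric motions with the mass of the star. Let $r=x\xi(t,x)$ be the radius of the shell that encloses the mass $\bar m(x)$. Our unknown is the relative change of volume $v=(\xi^3-1)/3$. Define
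\[
Dv=x^{-2}(x^3v)_x,\qquad D^*s=-\frac{(\bar Ps)_x}{x\br}=gs-\frac{\bar P}{x\br}\,s_x .
\]
The density of the shell is $\rho=\br/(1+Dv)$. The momentum equation is
\[
x\xi_{tt}+\xi^2\br^{-1}P(\rho)_x+xg\xi^{-2}=0 .
\]
After division by $x\xi^2$ it becomes
\begin{equation}\label{eq}
\cN(v)\equiv a(v)v_{tt}+\tfrac12a'(v)v_t^2+\cG(v)=0,\qquad \cG(v)\equiv D^*\fp(Dv)+g\,(a(v)-1),
\end{equation}
where
\[
a(v)=(1+3v)^{-4/3},\qquad \fp(s)=\fp(x,s)=1-P\big(\br/(1+s)\big)/\bar P .
\]
Note that $\fp(0)=0$ and $\fp_s(0)=\Gamma$. The star is $v=0$, and the linearized equation is
\[
v_{tt}+Lv=0,\qquad L=D^*\Gamma D-4g .
\]

We use the Hilbert spaces $X=L^2(\br x^4dx)$ and $Z=L^2(\bar Px^2dx)$, with inner products $\ip{\cdot}{\cdot}$ and $\ip{\cdot}{\cdot}_Z$. We also use the Banach algebra $\cA$ with norm
\[
\|s\|_\cA=\|s\|_\infty+\|(R-x)x^{-1}s_x\|_\infty .
\]
With $D^{-1}s=x^{-3}\int_0^xy^2s\,dy$, we set
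\[
Y=D^{-1}Z,\quad\|v\|_Y=\|Dv\|_Z,\qquad \cB=D^{-1}\cA,\quad\|v\|_\cB=\|Dv\|_\cA .
\]
Functions in $\cB$ are Lipschitz on $[0,R]$, and $\|v\|_\infty\le\frac13\|Dv\|_\infty$. The operator $L$ is self-adjoint on $X$ with form domain $Y$ and has discrete spectrum (Lemma \ref{spec}). The number $n^u(\mu)$ of growing modes is the number of its negative eigenvalues.

Up to a factor $4\pi$, the energy relative to the star is $H=\frac12\ip{a(v)v_t}{v_t}+V(v)$, where
\[
V(v)=\int_0^R\Big(\int_0^{Dv}\fp(x,s)\,ds\Big)\bar Px^2dx+\int_0^Rg\,\big(1-(1+3v)^{-1/3}-v\big)\br x^4dx .
\]

A \emph{smooth solution} on an interval $I$ is a function $v\in C^\infty(I;\cB)$ with $\|v\|_\cB\le1/2$ that satisfies \eqref{eq}. It conserves $H$, its flow map is bi-Lipschitz, and by the equation it is $C^\infty$ for $0<x<R$. Since $\partial_r\fh(\rho)=-r_{tt}-\bar m/r^2$, the physical vacuum condition persists when $v_t$ and $v_{tt}$ are small. This will be so for all the solutions we construct.

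\subsection{Main Result}

The star is \emph{unstable} if there is $\theta>0$ with the following property. For every $k$ and every $\delta>0$, there is a smooth solution on some interval $[0,T]$ with
\[
\sum_{j\le k}\|\partial_t^jv(0)\|_\cB\le\delta\quad\text{ but }\quad\|v(T)\|_X\ge\theta .
\]
A smooth solution $v\not\equiv0$ on $(-\infty,T]$ \emph{emanates} from the star if $\|\partial_t^jv(t)\|_\cB\to0$ as $t\to-\infty$ for every $j$. If such a solution exists, its time translates show that the star is unstable.

Given $\Lambda\ge2$, call $v\in C([0,T);X)$ a \emph{$\Lambda$-admissible motion} if at every time $v\in Y$, $v_t\in X$, $\Lambda^{-1}\le1+Dv\le\Lambda$ and $H(t)\le H(0)$. This class contains the smooth solutions and also allows shocks. The star is \emph{stable} if for all $\Lambda\geq 2$ and $\eta>0$ there is $\delta>0$ such that every $\Lambda$-admissible motion satisfies
\[
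\|v(0)\|_Y+\|v_t(0)\|_X\le\delta\quad\Longrightarrow\quad\sup_t\big(\|v(t)\|_Y+\|v_t(t)\|_X\big)\le\eta .
\]
An unstable star is not stable. Finally, we say that $M$ \emph{increases through} $\mu$ if there are $\mu_-<\mu<\mu_+$, arbitrarily close to $\mu$, with $M(\mu_-)<M(\mu)<M(\mu_+)$.

\begin{theorem}\label{main}
Consider any star, with central density $\mu$.
\begin{enumerate}
\item If $n^u(\mu)>0$, or if $M$ does not increase through $\mu$, then the star is unstable. In particular, the star is unstable at every local extremum of $M$.
\item Suppose that $n^u(\mu)=0$, that $M$ increases through $\mu$, and that $M-M(\mu)$ does not change sign infinitely often near $\mu$. Then the star is stable.
\end{enumerate}
Hence, if $P$ is real analytic on $(0,\infty)$, the star is stable when $n^u(\mu)=0$ and $M$ is strictly increasing near $\mu$, and it is unstable in all other cases.
\end{theorem}

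The next theorem describes the escaping solutions.

\begin{theorem}\label{ancient}
\begin{enumerate}
\item Let $n=n^u(\mu)\ge1$, and let $L\phi_j=-\lambda_j^2\phi_j$ with $\lambda_1>\dots>\lambda_n>0$ and $\|\phi_j\|_X=1$. There is a family of distinct solutions $v_\alpha$, $\alpha\in\mathbb R^n\setminus\{0\}$, emanating from the star. If $\alpha_j$ is the last nonzero entry of $\alpha$, then $v_\alpha=\alpha_je^{\lambda_jt}\phi_j+o(e^{\lambda_jt})$ in $\cB$ as $t\to-\infty$. If $M'(\mu)\ne0$, every solution emanating from the star agrees with some $v_\alpha$ on their common interval.
\item Let $n^u(\mu)=0$. Suppose that $(M(\mu')-M(\mu))(\mu'-\mu)\le0$ for $\mu'$ in a one-sided neighborhood of $\mu$, and that $M$ is not constant on any neighborhood on that side. Then a solution emanates from the star, with central density on that side of $\mu$. If $M-M(\mu)$ vanishes to finite order $k$, then $k\ge2$ and $\|v(t)\|_X\approx|t|^{-2/(k-1)}$ as $t\to-\infty$.
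\end{enumerate}
\end{theorem}

\begin{corollary}\label{LE}
Up to time translation, exactly two solutions emanate from a Lane-Emden star with $6/5<\gamma<4/3$. They are $v_\pm=\pm e^{\lambda_1t}\phi_1+O(e^{2\lambda_1t})$. Near $t=-\infty$ the central density decreases along one of them and increases along the other.
\end{corollary}

\begin{remark}
The main theorem of \cite{J} follows by starting $v_\pm$ at the time $\lambda_1^{-1}\ln\delta$. The data then have size $O(\delta)$ together with any given number of time derivatives, and the escape time is $\lambda_1^{-1}\ln(1/\delta)+O(1)$. The escape is also visible in the Eulerian density, because
\[
\|v\|_X^2\lesssim\int|r-x|\,d\bar m\lesssim\|\rho-\br\|_{L^1(\mathbb R^3)} .
\]
Here the middle integral is the area between the graphs of the two enclosed mass functions.
\end{remark}

\begin{remark}
At a nondegenerate maximum of $M$ with $n^u=0$, the star contracts away from equilibrium at the rate $|t|^{-2}$. A perturbation of size $\delta$ on this orbit escapes in a time of order $\delta^{-1/2}$. Such maxima occur for many pressure laws \cite{LZ}.
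\end{remark}

\begin{remark}
We need more smoothness of $P$ than the conditional theorems of \cite{LW}, and we construct particular escaping solutions, whereas \cite{LW} treats whole classes of data. Our stability statement is conditional and radial. For $M'(\mu)\neq0$ it is close to \cite{LWZ}, which also allows nonradial perturbations; what is added here is the case $M'(\mu)=0$. Two matters remain undecided. One is the case in which $n^u=0$, $M$ increases through $\mu$, and $M-M(\mu)$ changes sign infinitely often. The other is the later fate of the escaping solutions. In particular, we do not prove that the contracting orbit in Corollary \ref{LE} ends in collapse.
\end{remark}

The proof does not use a local existence theory. We build an approximate solution with an error that vanishes to infinite order, and we correct it by a Nash-Moser iteration that smooths in time only. Spatial regularity is recovered by two explicit integrations, so the expansion of $P$ at the vacuum plays no role. At a turning point the approximate solution drifts slowly along a curve of almost static configurations. The main difficulty is then to control the linearized flow around this drift for arbitrarily long times, however flat $M$ may be. We do so by splitting off the time derivative of the approximate solution. The one term of the resulting energy identity that is not integrable in time has a favorable sign.

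Several ideas come from earlier work. Estimating time derivatives first and recovering spatial ones from the equation follows Jang \cite{J}. High-order approximate solutions were used for instability by Grenier \cite{Gr}. Makino \cite{Ma} applied the Nash-Moser theorem to gaseous stars on fixed time intervals, and our iteration is a variant of that of Saint Raymond \cite{SR}. Algebraically decaying motions at degenerate equilibria are classical in finite dimensions, in Kozlov's work on the converse of the Lagrange-Dirichlet theorem; see \cite{KF}. For unstable manifolds of other quasilinear equations, see Shatah and Zeng \cite{SZ}.

Section \ref{S3} studies $L$ and relates it to the mass curve. Section \ref{S4} turns approximate solutions into exact ones. The instability results are proved in Section \ref{S5}, and the stability result in Section \ref{S6}.

\section{The linearized operator and the mass curve}\label{S3}

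\subsection{Weighted bounds}

We invert $D^*$ by
\[
(D^*)^{-1}f=\bar P^{-1}\int_x^R\br\,yf\,dy .
\]
Fix an integer $N\ge1$ with $\br^{-1/(2N)}\in L^1(0,R)$. Define spaces $W_i$ by
\[
\|f\|_{W_0}=\|x^{3/2}\br^{1/2}f\|_\infty,\qquad\|f\|_{W_i}=\|\br^{(N-i)/(2N)}f\|_\infty\quad(1\le i\le N),\qquad W_{N+1}=\cB .
\]
Thus $W_N=L^\infty$, and every $W_i$ is contained in $X$.

\begin{lemma}\label{ell}
\begin{enumerate}
\item $Y\subset W_0$, and $Y$ is compactly embedded in $X$. For $f\in X$ and $v\in Y$ we have $\ip fv=\ip{(D^*)^{-1}f}{Dv}_Z$.
\item $D^*:\cA\to L^\infty$ is an isomorphism, and for $0\le i\le N$
\begin{equation}\label{gain}
\|D^{-1}\big(\beta\,(D^*)^{-1}f\big)\|_{W_{i+1}}\lesssim\|\beta\|_\cA\|f\|_{W_i}.
\end{equation}
\item On the ball $\|v\|_\cB<3/4$, the maps $v\mapsto\fp(Dv),\ \fp_s(Dv)^{\pm1}\in\cA$, $\cG(v)\in L^\infty$ and $V(v)\in\mathbb R$ are smooth, with bounded derivatives of each order. Moreover $V'(v)h=\ip{\cG(v)}h$.
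\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{vac}, $(1/\br)_x\approx x/\bar P$, and hence $\int_0^xy^2\bar P^{-1}dy\lesssim x^3/\br(x)$. The Cauchy-Schwarz inequality gives $|v(x)|\lesssim x^{-3/2}\br^{-1/2}\|v\|_Y$. Weak convergence in $Y$ implies pointwise convergence, so compactness follows by dominated convergence. The identity in the first item is Fubini's theorem.

Next let $|f|\le x^{-3/2}\br^{-\vartheta}$ with $0\le\vartheta\le1/2$. Since $\br$ decreases,
\[
|(D^*)^{-1}f|\le\bar P^{-1}\br^{1-\vartheta}\int_x^Ry^{-1/2}dy\lesssim\br^{-\vartheta}.
\]
In particular $s=(D^*)^{-1}f$ is bounded when $f$ is. The formula $\bar Ps_x/(x\br)=gs-f$ then shows that $s\in\cA$. The operator $D^*$ is injective on $\cA$ because $\bar P(R)=0$. This proves the isomorphism and the case $i=N$ of \eqref{gain}. For $i<N$ we use in addition that, with $\kappa=1/(2N)\le\vartheta$,
\[
D^{-1}\br^{-\vartheta}\le\br^{\kappa-\vartheta}D^{-1}\br^{-\kappa}\lesssim\br^{\kappa-\vartheta}.
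\]

Finally, regard $\fp$ as a function of $(\br,s)$. When $1+s$ lies in a compact subset of $(0,\infty)$, \eqref{P} shows that $\fp_s\approx1$ and that $\partial_s^k\fp$ and $\br\,\partial_{\br}\partial_s^k\fp$ are bounded. By \eqref{vac}, $(R-x)x^{-1}\partial_x\partial_s^k\fp$ is bounded too. The third item follows from these bounds and the first two items.
\end{proof}

We will often apply \eqref{gain} repeatedly in order to pass from $Y$ to $\cB$. We call this the \emph{elliptic bootstrap}.

\begin{lemma}\label{spec}
The operator $L$, defined by the form $\ip{\Gamma Dv}{Dv}_Z-4\ip{gv}v$ on $Y$, has compact resolvent.
\begin{enumerate}
\item If $v\in Y$ and $(L+\kappa)v\in L^\infty$ for some real $\kappa$, then $v\in\cB$. Hence $L+\kappa$ is an isomorphism between the subspaces of $\cB$ and of $L^\infty$ that are $X$-orthogonal to its kernel.
\item The eigenvalues are simple, and no eigenfunction vanishes at $x=0$. The lowest eigenfunction can be taken nonnegative.
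\item If $\ker L\neq0$, then $M'(\mu)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The resolvent is compact by Lemma \ref{ell}. If $(L+\kappa)v=f$, then
\[
v=D^{-1}\Gamma^{-1}(D^*)^{-1}\big(f+(4g-\kappa)v\big),
\]
and the elliptic bootstrap gives the first item. If $L\phi=\kappa\phi$ on $[0,R)$ and $D\phi$ is continuous at $0$, then
\[
\Gamma\bar PD\phi(x)=3(\Gamma\bar P\phi)(0)-\int_0^x\br\,y\,(4g+\kappa)\phi\,dy .
\]
By Gronwall's inequality, $\phi(0)$ determines $\phi$. The form is unchanged when $v$ is replaced by $|v|$. This proves the second item.

For the third, write nearby stars in the coordinate $x$ on compact subsets of $[0,R)$, and differentiate with respect to $\mu$. We find that $\varphi=-\partial_\mu\bar m/(4\pi x^3\br)$ solves $L\varphi=0$ on $[0,R)$, with $\varphi(0)\neq0$. So any element of the kernel is a multiple of $\varphi$. By \eqref{hODE}, $\partial_\mu\bar m(x)\to M'(\mu)$ as $x\to R$. Thus $\varphi$ is unbounded unless $M'(\mu)=0$.
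\end{proof}

\subsection{The reduced potential}

The next lemma expresses the restoring force along the neutral mode through the mass curve.

\begin{lemma}\label{mass}
Let $n^u(\mu)=0$.
\begin{enumerate}
\item If $\ker L=0$, then $M'(\mu)>0$.
\item Let $\ker L$ be spanned by $\phi\ge0$, with $\|\phi\|_X=1$. For small $q$ there is a smooth curve $\bar v(q)\in\cB$ with $\bar v(0)=0$ and $\bar v'(0)=\phi$ such that, with $U(q)=V(\bar v(q))$,
\[
\ip{\bar v(q)}\phi=q,\qquad\cG(\bar v(q))=U'(q)\phi,\qquad U(0)=U'(0)=U''(0)=0 .
\]
There are smooth functions $\mu(q)$ and $k(q)>0$, with $\mu(0)=\mu$ and $\mu'(0)=-3\mu\phi(0)<0$, such that
\begin{equation}\label{UM}
U'(q)=k(q)\big(M(\mu)-M(\mu(q))\big).
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Give the shell at $r=x\xi$ the density $(1+\nu)\br/(1+Dv)$. This configuration has mass $(1+\nu)M(\mu)$ and central density $(1+\nu)\mu/(1+Dv(0))$. It is static exactly when
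\[
\cG(v,\nu)\equiv D^*\fp\Big(\frac{Dv-\nu}{1+\nu}\Big)+g\big((1+\nu)^2a(v)-1\big)=0 .
\]
We have $\cG(v,0)=\cG(v)$. Since $L1=3D^*\Gamma-4g$,
\[
\partial_\nu\cG(0,0)=2g-D^*\Gamma=\tfrac23g-\tfrac13L1 .
\]

Suppose that $L>0$. The implicit function theorem gives stars $v(\nu)$ with $v'(0)=\frac13-\frac23z$, where $z=L^{-1}g$. The derivative of their central density at $\nu=0$ is $\frac23\mu Dz(0)$. Now $z$ is the unique minimizer of $\frac12\ip{Lz}z-\ip gz$, and $|z|$ does at least as well, so $z\ge0$. Hence $\Gamma Dz=(D^*)^{-1}(g+4gz)\ge1$, and $M'(\mu)>0$.

In the second case, the implicit function theorem gives smooth functions $\bar v(q,\nu)$ and $F(q,\nu)$, vanishing at the origin, with
\[
\ip{\bar v}\phi=q,\qquad\cG(\bar v,\nu)=F\phi .
\]
At the origin, $\bar v_q=\phi$, $F_q=0$ and $F_\nu=\frac23\ip g\phi>0$. So the zeros of $F$ form a curve $\nu(q)$ with $\nu'(0)=0$, and $F(q,0)$ equals $-\nu(q)$ times a smooth positive function. The configuration $\bar v(q,\nu(q))$ is a star. Its central density $\mu(q)$ satisfies $\mu'(0)=-\mu D\phi(0)=-3\mu\phi(0)$, and $M(\mu(q))=(1+\nu(q))M(\mu)$. It remains to put $\bar v(q)=\bar v(q,0)$ and to note that $U'=\ip{\cG(\bar v)}{\bar v'}=F(q,0)$.
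\end{proof}

\section{From approximate to exact solutions}\label{S4}

In this section we show that an approximate solution can be corrected to an exact one, provided that a single low-order linear estimate holds.

Let $I=(t_-,t_+]$ with $t_-\ge-\infty$. Let $\omega:I\to[2,\infty)$ be smooth and nonincreasing, with
\begin{equation}\label{H1}
\int_I\omega^{-1}dt\le C_0,\qquad|\partial_t^j\omega|\le C_j\,\omega\quad(j\ge1).
\end{equation}
Then $\int_{t_-}^t\omega^{-m-1}\le C_0\,\omega(t)^{-m}$ for $m\ge0$. We use norms in which $\omega$ counts as one time derivative:
\[
\|\psi\|_k=\sup_I\sum_{j\le k}\omega^{k-j}\|\partial_t^j\psi\|_\cB,\qquad|f|_k=\sup_I\sum_{j\le k}\omega^{k-j}\|\partial_t^jf\|_\infty .
\]
Let $E$ and $F$ be the spaces of smooth functions, with values in $\cB$ and $L^\infty$ respectively, for which all these norms are finite. If $t_-$ is finite, we also require that the extension by zero to $t\le t_-$ be smooth. A function \emph{vanishes in the past} if it is zero for $t\le t_0$, for some finite $t_0\ge t_-$.

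The approximate solution $v_*\in C^\infty(I;\cB)$ and the error $f_*\in F$ are assumed to satisfy
\begin{equation}\label{H2}
\|v_*\|_\cB\le\tfrac14,\qquad\|\partial_t^jv_*\|_\cB\le C_j,\qquad\int_I\|\partial_tv_*\|_\cB\,dt\le C_0,\qquad|f_*|_j\le C_j .
\end{equation}
The linearization of $\cN$ at $v$ is
\begin{equation}\label{lin}
\cL[v]h=(ah_t)_t+D^*(bDh)+ch,
\end{equation}
where $a=a(v)$, $b=\fp_s(Dv)$ and $c=a'(v)(v_{tt}+g)+\frac12a''(v)v_t^2$. For $Y$-valued $h$ we understand \eqref{lin} weakly, by testing with elements of $Y$.

The last hypothesis is the \emph{basic estimate}. We assume that there is an integer $d_0\ge6$ with the following property. If $\psi\in E$ with $\|\psi\|_6\le1$, if $h\in C^\infty(I;Y)$ vanishes in the past, and if $\cL[v_*+\psi]h=f$, then
\begin{equation}\label{H3}
\sup_I\omega^m\big(\|h_t\|_X+\|h\|_Y\big)\le C_m\sup_I\omega^{m+d_0}\|f\|_X\qquad(m\ge0).
\end{equation}

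\begin{proposition}\label{shadow}
Assume \eqref{H1}, \eqref{H2} and \eqref{H3}. There are constants $\omega_*$ and $C_k'$, depending only on the star, on $d_0$ and on the sequence $(C_j)$, with the following property. If $\omega(t_+)\ge\omega_*$, there exists $\psi\in E$ such that $\|v_*+\psi\|_\cB\le1/2$ and
\[
\cN(v_*+\psi)=\cN(v_*)-f_*,\qquad\|\psi\|_k\le C_k'\quad(k\ge0).
\]
\end{proposition}

All constants in the rest of this section depend only on the same data and on the indices involved.

\subsection{Smoothing in time}

Fix a smooth $\chi$ with $\chi=1$ on $(-\infty,1]$ and $\chi=0$ on $[2,\infty)$. Fix also a Schwartz function $\mathsf k$ supported in $[0,\infty)$, with $\int\mathsf k=1$ and $\int s^j\mathsf k=0$ for all $j\ge1$. A continuous, rapidly decreasing kernel on $[1,\infty)$ with these moments is given in \cite[Ch.~VI, \S3.2]{St}, and a smooth average of its dilates is Schwartz. For $\theta\ge1$ put
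\[
S_\theta h=\chi(\omega/\theta)\,(\mathsf k_\theta*h),\qquad\mathsf k_\theta(t)=\theta\,\mathsf k(\theta t).
\]

\begin{lemma}\label{smooth}
For $j,k\ge0$ we have
\[
\|S_\theta h\|_{k+j}\lesssim\theta^j\|h\|_k,\qquad\|h-S_\theta h\|_k\lesssim\theta^{-j}\|h\|_{k+j}.
\]
The same bounds hold for the norms $|\cdot|_k$.
\end{lemma}

\begin{proof}
By \eqref{H1}, the derivatives of $\chi(\omega/\theta)$ are bounded uniformly in $\theta$. The convolution involves only earlier times, at which $\omega$ is no smaller. Hence
\[
\|\partial_t^i(\mathsf k_\theta*h)\|_\cB\lesssim\theta^{(i-k)_+}\omega^{-(k-i)_+}\|h\|_k .
\]
The first bound follows because $\omega\le2\theta$ on the support of $\chi(\omega/\theta)$. For the second, write
\[
h-S_\theta h=(1-\chi)h+\chi\,(h-\mathsf k_\theta*h).
\]
The first term is supported where $\omega\ge\theta$. For the other term, Taylor's formula and the vanishing moments give
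$\|\partial_t^i(h-\mathsf k_\theta*h)(t)\|_\cB\lesssim\theta^{-j}\sup_{s\le t}\|\partial_t^{i+j}h(s)\|_\cB$.
\end{proof}

Optimizing in $\theta$ gives the interpolation inequalities
\begin{equation}\label{interp}
\|h\|_k\lesssim\|h\|_i^{\frac{j-k}{j-i}}\|h\|_j^{\frac{k-i}{j-i}}\qquad(i<k<j),
\end{equation}
and likewise for $|\cdot|_k$. Put
\[
\cF(\psi)=\cN(v_*+\psi)-\cN(v_*)+f_* .
\]
By Lemma \ref{ell} and the chain rule, $\partial_t^j(\cF(\psi)-f_*)$ is bounded by a sum of nonempty products $\prod_i\|\partial_t^{j_i}\psi\|_\cB$ with $\sum_i(j_i-2)_+\le j$. We place the weight on one factor and use \eqref{interp}. This gives
\begin{equation}\label{tameF}
|\cF(\psi)|_k\lesssim1+\|\psi\|_{k+2}\qquad\text{if }\|\psi\|_2\le1 .
\end{equation}
In the same way, the coefficients of $\cL[v_*+\psi]$ satisfy
\begin{equation}\label{coef}
A_i\equiv\sup_I\sum_{l\le i}\big(\|\partial_t^l(a,c)\|_\infty+\|\partial_t^l(b,b^{-1})\|_\cA\big)\lesssim1+\|\psi\|_{i+2}.
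\end{equation}

\subsection{The linear estimates}

\begin{lemma}\label{inverse}
There is an integer $d\ge6$ such that, for $\psi\in E$ with $\|\psi\|_d\le1$ and for $f\in F$, the equation $\cL[v_*+\psi]h=f$ has a solution $h\in E$ with
\[
\|h\|_k\lesssim|f|_{k+d}+\|\psi\|_{k+d}|f|_d\qquad(k\ge0).
\]
\end{lemma}

\begin{proof}
Assume first that $f$ vanishes in the past, and let $h\in C^\infty(I;Y)$ be a solution that vanishes in the past. Write $h^{(j)}=\partial_t^jh$ and $e_j=\|h^{(j+1)}\|_X+\|h^{(j)}\|_Y$.

\emph{Step 1: energy inequalities.} Let $j\ge1$. Differentiate the equation $j$ times and test it with $h^{(j+1)}$. The commutator in the pressure term is $D^*G$, where $G=\sum_{i=1}^j\binom jib^{(i)}Dh^{(j-i)}$. We write
\[
\ip G{Dh^{(j+1)}}_Z=\frac d{dt}\ip G{Dh^{(j)}}_Z-\ip{G_t}{Dh^{(j)}}_Z .
\]
The only terms quadratic in top-order derivatives carry a factor $a_t$ or $b_t$. Therefore
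\begin{multline*}
\frac d{dt}\Big[\tfrac12\ip{ah^{(j+1)}}{h^{(j+1)}}+\tfrac12\ip{bDh^{(j)}}{Dh^{(j)}}_Z+\ip G{Dh^{(j)}}_Z\Big]\\
\lesssim\|(a_t,b_t)\|_\infty\,e_j^2+\Big(\|f^{(j)}\|_X+\sum_{l<j}A_{j+1-l}\,e_l\Big)e_j ,
\end{multline*}
and $\|G\|_Z\lesssim\sum_{l<j}A_{j-l}e_l$. By \eqref{H1} and \eqref{H2}, $\int_I\|(a_t,b_t)\|_\infty dt\lesssim1$. Gronwall's inequality gives
\begin{equation}\label{ej}
e_j(t)\lesssim\int_{t_-}^t\|f^{(j)}\|_X+\sum_{l<j}A_{j+1-l}\Big(\sup_{s\le t}e_l(s)+\int_{t_-}^te_l\Big).
\end{equation}
These inequalities, together with the ordinary energy inequality for $e_0$ on bounded intervals, also hold for Galerkin approximations in $Y$. Hence a solution $h$ as above exists.

\emph{Step 2: weights.} Let $\|\psi\|_{d_0}\le1$ and put $T_k=|f|_{k+d_0}+\|\psi\|_{k+d_0}|f|_{d_0}$. By \eqref{interp}, $(1+\|\psi\|_{i+d_0})T_k\lesssim T_{k+i}$. With \eqref{coef} and $d_0\ge4$, this gives
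\begin{equation}\label{AT}
A_{i+2}T_k\lesssim T_{k+i}\qquad(i,k\ge0).
\end{equation}
We claim that $\sup_I\omega^me_j\lesssim T_{j+m}$ for all $j,m\ge0$. For $j=0$ this is \eqref{H3}. For $j\ge1$ we use \eqref{ej}, induction on $j$, and \eqref{AT}:
\[
\sup_I\omega^me_j\lesssim|f|_{j+m+1}+\sum_{l<j}A_{j+1-l}\,T_{l+m+1}\lesssim T_{j+m}.
\]

\emph{Step 3: the elliptic bootstrap.} The equation can be written as
\[
h=D^{-1}b^{-1}(D^*)^{-1}\big(f-(ah_t)_t-ch\big).
\]
We claim that $h$ is smooth with values in $W_i$ for $0\le i\le N+1$, and that
\[
\sup_I\omega^m\|h^{(j)}\|_{W_i}\lesssim T_{j+m+2i}\qquad(j,m\ge0).
\]
For $i=0$ this is Step 2. To pass from $i$ to $i+1$, differentiate the formula $j$ times and use \eqref{gain}. Each term containing $h$ is bounded by $A_{j_1}A_{j_2}T_{j_3+m+2i}$ with $j_1+j_2+j_3\le j+2$. Each term containing $f$ is bounded by $A_{j_1}T_{j-j_1+m}$. By \eqref{AT}, all of these are $\lesssim T_{j+m+2i+2}$. The case $i=N+1$ is the desired estimate, with $d=d_0+2N+2$.

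If $t_-$ is finite, every $f\in F$ vanishes in the past. Otherwise $\omega\to\infty$ as $t\to-\infty$. Then the functions $\chi(\omega/\theta)f$ vanish in the past and converge to $f$ in each norm as $\theta\to\infty$. By linearity and the estimate, the corresponding solutions converge in $E$.
\end{proof}

\subsection{Proof of Proposition \ref{shadow}}

If $\|\psi\|_{2d}\le1$ and $\|\psi+h\|_{2d}\le1$, the chain rule gives
\begin{equation}\label{quad}
|\cF(\psi+h)-\cF(\psi)-\cF'(\psi)h|_d\lesssim\|h\|_{2d}^2 .
\end{equation}
Also $|\cF'(\psi)h|_d\lesssim\|h\|_{2d}$ for every $h\in E$, where $\cF'(\psi)=\cL[v_*+\psi]$.

Let $\theta_0\ge2$ be large, $\theta_{n+1}=\theta_n^{3/2}$ and $\psi_0=0$. Given $\psi_n$, let $h_n$ be the solution of $\cF'(\psi_n)h_n=-\cF(\psi_n)$ from Lemma \ref{inverse}, and put $\psi_{n+1}=\psi_n+S_{\theta_n}h_n$. We prove by induction that
\begin{equation}\label{ind}
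\|\psi_n\|_{2d}\le1,\qquad|\cF(\psi_n)|_d\le\theta_n^{-10d}.
\end{equation}
The implicit constants below do not depend on $n$ or $\theta_0$.

Assume \eqref{ind} up to the index $n$. Lemma \ref{inverse} and \eqref{tameF} give
\[
\|h_n\|_0\lesssim\theta_n^{-10d},\qquad\|h_n\|_k\lesssim1+\|\psi_n\|_{k+2d},
\]
and likewise for the earlier indices. By Lemma \ref{smooth}, for $k\ge2d$ and $i\le n$,
\[
1+\|\psi_{i+1}\|_k\le B_k\,\theta_i^{2d}\,(1+\|\psi_i\|_k)
\]
with some constants $B_k$. Since $\prod_{i<n}\theta_i\le\theta_n^2$, it follows that $1+\|\psi_n\|_k\le B_k^n\theta_n^{4d}\lesssim\theta_n^{5d}$. Hence $\|h_n\|_k\lesssim\theta_n^{5d}$ for every $k$.

Next, $\|S_{\theta_i}h_i\|_{2d}\lesssim\theta_i^{-8d}$ for $i\le n$. So $\|\psi_{n+1}\|_{2d}\le1$ if $\theta_0$ is large. By \eqref{quad},
\[
|\cF(\psi_{n+1})|_d\lesssim\|h_n-S_{\theta_n}h_n\|_{2d}+\|S_{\theta_n}h_n\|_{2d}^2\lesssim\theta_n^{-21d}\|h_n\|_{23d}+\theta_n^{-16d}\lesssim\theta_n^{-16d}.
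\]
For large $\theta_0$ this is at most $\theta_n^{-15d}=\theta_{n+1}^{-10d}$. We fix such a $\theta_0$. Since $|\cF(0)|_d\le|f_*|_{d+1}/\omega(t_+)$, the induction starts when $\omega(t_+)$ is large enough.

Interpolating between the indices $0$ and $2k$ gives $\|S_{\theta_n}h_n\|_k\lesssim\theta_n^{-5d/2}$. So $\psi_n$ converges in every norm, with uniform bounds, to a zero $\psi$ of $\cF$. Finally $\|\psi\|_\cB\le\omega^{-2d}\le1/4$. \qed

\section{Nonlinear instability}\label{S5}

\subsection{Stars with a growing mode}

Here we prove the first part of Theorem \ref{ancient} and Corollary \ref{LE}. Put $\varkappa=\lambda_n/4$. In this subsection, a bound $O(e^{\nu t})$ applies to a function and to each of its time derivatives, as $t\to-\infty$.

\medskip
\emph{Existence.} We look for a formal solution $\sum_\nu e^{\nu t}p_\nu(t)$. Here $\nu$ runs over the discrete set of nonempty finite sums of the $\lambda_j$, with repetitions allowed, and each $p_\nu$ is a polynomial with coefficients in $\cB$. Expanding \eqref{eq} gives
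\[
\big((\partial_t+\nu)^2+L\big)p_\nu=r_\nu ,
\]
where $r_\nu$ is an $L^\infty$-valued polynomial determined by the $p_{\nu'}$ with $\nu'\le\nu-\lambda_n$.

If $\nu$ is not one of the $\lambda_j$, then $L+\nu^2$ is invertible by Lemma \ref{spec}, and there is a unique polynomial solution. If $\nu=\lambda_j$, the same is true on the orthogonal complement of $\phi_j$. On $\phi_j$ the operator is $\partial_t^2+2\nu\partial_t$, which maps onto the polynomials and has the constants as its kernel. We fix the free constant by $\ip{p_{\lambda_j}(0)}{\phi_j}=\alpha_j$.

Borel summation, with cutoffs in $t$, gives a function $v_*$ that has this asymptotic expansion. Then $v_*=O(e^{\varkappa t})$, and $f_*=\cN(v_*)$ is $O(e^{\nu t})$ for every $\nu$. With $\omega=e^{-\varkappa t}$, conditions \eqref{H1} and \eqref{H2} hold on $(-\infty,t_+]$, uniformly for all sufficiently negative $t_+$.

For \eqref{H3}, let $\cE=\ip{ah_t}{h_t}+\ip{bDh}{Dh}_Z$. Testing the linear equation with $h_t$ gives $\cE'\le2C\cE+2\|f\|_X\|h_t\|_X$, with $C$ uniform for $\|\psi\|_6\le1$. Hence
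\[
\cE(t)^{1/2}\lesssim\int_{-\infty}^te^{C(t-s)}\|f(s)\|_X\,ds ,
\]
and \eqref{H3} holds for any $d_0>C/\varkappa$. Proposition \ref{shadow} now gives a solution $v_\alpha$ with the same expansion as $v_*$. Different $\alpha$ give different expansions, and the leading term is as stated. We put $v_0=0$.

\medskip
\emph{Classification.} Let $M'(\mu)\neq0$, so that $\ker L=0$ by Lemma \ref{spec}. Let $v$ emanate from the star, and let $v^u$ be its projection onto the span of $\phi_1,\dots,\phi_n$. We have $H=0$, and $V(v)=\frac12\ip{Lv}v+o(\|v\|_Y^2)$ as $t\to-\infty$. Since $L$ is coercive on the orthogonal complement of that span,
\[
\|v_t\|_X^2+\|v\|_Y^2\lesssim\|v^u\|_X^2
\]
near $-\infty$. Testing \eqref{eq} with $v^u/a(v)$ then gives
\[
\ip{v_{tt}}{v^u}=-\ip{Lv^u}{v^u}+o(\|v^u\|_X^2).
\]
So $y=\|v^u\|_X^2$ satisfies $y''\ge\lambda_n^2y$ near $-\infty$. As $y\to0$, the maximum principle gives $y\lesssim e^{\lambda_nt}$. All time derivatives of $v$ are bounded, so interpolation in $t$ gives $v=O(e^{\varkappa t})$ in $Y$.

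By the mean value theorem, the difference $h$ of two smooth solutions satisfies
\begin{equation}\label{diff}
\tilde ah_{tt}+D^*(\tilde bDh)+\tilde c_1h_t+\tilde c_0h=0 .
\end{equation}
Here $\tilde a,\tilde b\approx1$. For the solutions under consideration, the coefficients and all their time derivatives are bounded, in $\cA$ for $\tilde b$ and in $L^\infty$ for the others. Applying the elliptic bootstrap to \eqref{diff} with $h=v$, we get $v=O(e^{\varkappa t})$ in $\cB$.

Suppose now that $h=v-v_\alpha$ is $O(e^{\nu t})$ in $\cB$ for some $\alpha$ and some $\nu\ge\varkappa$. This is true for $\alpha=0$ and $\nu=\varkappa$. Then $h_{tt}+Lh=O(e^{(\nu+\varkappa)t})$ in $L^\infty$. Put $\nu'=\nu+\varkappa/2$. We solve the ordinary differential equations for the components $\ip h{\phi_j}$, and we use the energy estimate from $t=-\infty$ on their orthogonal complement. This gives
\[
h=\sum_{\nu\le\lambda_j<\nu'}\delta_je^{\lambda_jt}\phi_j+O(e^{\nu't})
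\]
in $Y$, and then in $\cB$ by the elliptic bootstrap. Adding $\delta_j$ to $\alpha_j$ changes $v_\alpha$ by this same sum, up to $O(e^{\nu't})$. So we may replace $\nu$ by $\nu'$.

Once $\nu>\lambda_1$, the parameter $\alpha$ no longer changes. For this $\alpha$, $h$ is $O(e^{\nu t})$ for every $\nu$. The energy of \eqref{diff} satisfies $\cE'\le C\cE$, which forces $h=0$ on the common interval. Since $v\not\equiv0$, we have $\alpha\ne0$. This proves the first part of Theorem \ref{ancient}.

\medskip
\emph{Proof of Corollary \ref{LE}.} Here $M'(\mu)\ne0$, and $n=1$ by \cite{LZ}. All the $p_\nu$ are constants. By the classification, $v_\alpha(t+t_0)=v_{\alpha e^{\lambda_1t_0}}(t)$, so only the sign of $\alpha$ matters. The central density is $\mu/(1+3v(t,0))$, and $\phi_1(0)\neq0$ by Lemma \ref{spec}. \qed

\subsection{The slow drift at a turning point}

Suppose that $n^u(\mu)=0$ and that $M$ does not increase through $\mu$. Then $L$ has a kernel, by Lemma \ref{mass}, and $(M(\mu')-M(\mu))(\mu'-\mu)\le0$ on one side of $\mu$. We replace $(q,\phi)$ by $(-q,-\phi)$ if necessary, so that this side corresponds to $q>0$. By \eqref{UM},
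\begin{equation}\label{mono}
U'\le0\quad\text{on }[0,q_0]
\end{equation}
for some small $q_0>0$. After decreasing $q_0$ we are in one of two cases.
\begin{itemize}
\item[(A)] $U<0$ on $(0,q_0]$. We put $\epsilon=0$.
\item[(B)] $U=0$ on $[0,q_0]$, that is, $M$ is constant on this side. We let $\epsilon>0$ be a small parameter.
\end{itemize}
In both cases define the nondecreasing function
\[
\ell(q)=(\epsilon^2-U(q))^{1/3}\le1 .
\]
Let $S^m$ be the class of functions $G$ on $(0,q_0]$ such that $\|\partial_q^jG\|\le C_j\ell^{m-j}$ for all $j$, uniformly in $\epsilon$. The values may lie in $\mathbb R$, $\cB$ or $L^\infty$. Orders add under multiplication, and $\partial_q$ lowers the order by one. Smooth functions on $[0,q_0]$ that do not depend on $\epsilon$ lie in $S^0$.

\begin{lemma}\label{symb}
We have $\ell^3\in S^3$. Consequently $\ell^m\in S^m$ for every real $m$, and $U'\in S^2$.
\end{lemma}

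\begin{proof}
Only case (A) and the first two derivatives need attention. Since $|U(q)|\lesssim q^3$, there is a constant $c>0$ such that $s=c\,\ell(q)\le q/2$. By monotonicity, $|U(q-is)-U(q)|\le\ell(q)^3$ for $i=1,2$. Taylor's formula gives
\[
\big|-isU'(q)+\tfrac12i^2s^2U''(q)\big|\lesssim s^3\qquad(i=1,2).
\]
Hence $|U'|\lesssim\ell^2$ and $|U''|\lesssim\ell$.
\end{proof}

We look for a motion $w(q(t))$ of energy $\epsilon^2$ along a curve $w$ in $\cB$ with $\ip w\phi=q$. Conservation of energy requires
\[
\tfrac12q_t^2=\Theta[w]\equiv\frac{\epsilon^2-V(w)}{\ip{a(w)w'}{w'}} .
\]
The denominator is bounded below because $\ip{w'}\phi=1$. With $\Theta=\Theta[w]$, the value of $\cN$ on this motion is
\[
\cR[w]=a(w)\big(2\Theta w''+\Theta'w'\big)+a'(w)\Theta\,(w')^2+\cG(w).
\]
Differentiating the identity $\Theta\ip{a(w)w'}{w'}+V(w)=\epsilon^2$ shows that
\begin{equation}\label{orth}
\ip{\cR[w]}{w'}=0 .
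\end{equation}

\begin{lemma}\label{curve}
For small $q_0$ there is a curve $w\in\bar v+S^2$ with $\ip w\phi=q$ and $\|w\|_\cB\le1/4$ such that $\cR[w]\in S^m$ for every $m$. Moreover,
\begin{equation}\label{Theta}
\Theta[w]\in\ell^3/\mathfrak m+S^4,\qquad\text{where }\ \mathfrak m(q)=\ip{a(\bar v)\bar v'}{\bar v'}.
\end{equation}
\end{lemma}

\begin{proof}
All curves below lie in the ball $\|w\|_\cB\le1/4$ and satisfy $\ip w\phi=q$. Let $w\in\bar v+S^2$. Then $w,w',w''\in S^0$. Since $\cG(\bar v)=U'\phi\in S^2$, we have $\cG(w)\in S^2$ and $V(w)\in U+S^4$. The denominator of $\Theta[w]$ lies in $\mathfrak m+S^1$. This gives \eqref{Theta} and $\cR[w]\in S^2$.

Now add $z\in S^m$ to $w$, with $m\ge2$. The numerator of $\Theta$ lies in $S^3$ and changes by $-\int_0^1\ip{\cG(w+sz)}z\,ds\in S^{m+2}$. The denominator changes by an element of $S^{m-1}$. So $\Theta$ changes by an element of $S^{m+2}$. It follows that $\Theta w''$ and $\Theta'w'$ change by elements of $S^{m+1}$, and
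\begin{equation}\label{pert}
\cR[w+z]-\cR[w]-\cG'(\bar v)z\in S^{m+1}.
\end{equation}

Start with $w_1=\bar v$, and suppose that $\cR[w_{m-1}]\in S^m$. By Lemma \ref{spec}, the linear system
\[
\cG'(\bar v(q))z_m=-\cR[w_{m-1}]+\kappa_m\phi,\qquad\ip{z_m}\phi=0
\]
is uniquely solvable for $(z_m,\kappa_m)$ when $q$ is small, and its solution operator is smooth in $q$. So $z_m,\kappa_m\in S^m$. Put $w_m=w_{m-1}+\chi(\ell/\ell_m)z_m$, where $\ell_m>0$ is so small that
\[
\|\partial_q^j(w_m-w_{m-1})\|_\cB\le2^{-m-3}\ell^{\,m-j-1/2}\qquad(j\le m).
\]
The cutoff alters $z_m$ only by a term that lies in every class $S^{m'}$. Thus \eqref{pert} gives $\cR[w_m]\in\kappa_m\phi+S^{m+1}$. Pairing with $w_m'$ and using \eqref{orth} and $\ip\phi{w_m'}=1$, we find that $\kappa_m\in S^{m+1}$. Hence $\cR[w_m]\in S^{m+1}$.

The limit $w=\lim w_m$ satisfies $w-w_m\in S^{m+1}$ for every $m$. One more use of \eqref{pert} finishes the proof.
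\end{proof}

Fix this $w$. Decreasing $q_0$ in case (A), or $\epsilon$ in case (B), we have $\Theta\approx\ell^3$. Define $q(t)$, $v_*$ and $\omega$ by
\[
q_t=\sigma\equiv\sqrt{2\Theta}\in S^{3/2},\qquad v_*=w(q(t)),\qquad\omega=\ell^{-2}.
\]
Let $I=(t_-,t_+]$ be the time interval on which $q$ runs over $(0,q_0]$.

In case (A) we have $t_-=-\infty$, because $\sigma\lesssim q^{3/2}$, and we take $f_*=\cN(v_*)$. In case (B) we normalize $t_-=0$ and take $f_*=(1-\chi(2t))\cN(v_*)$. Now $\partial_t=\sigma\partial_q$ maps $S^m$ to $S^{m+1/2}$, and
\[
\int_I\sigma\,dt=q_0,\qquad\omega^{-1}\lesssim\sigma .
\]
So \eqref{H1} and \eqref{H2} hold, with constants that do not deteriorate as $q_0$ and $\epsilon$ decrease. Since $\sigma_t=\Theta'(q)$, \eqref{Theta} and \eqref{mono} give
\begin{equation}\label{sign}
|\sigma_t|\lesssim\ell^2\lesssim\sigma,\qquad\sigma_t\ge-C\sigma^2 .
\end{equation}

\subsection{The basic estimate along the drift}

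\begin{lemma}\label{basic}
If $q_0$ and $\ell(q_0)$ are small enough, then \eqref{H3} holds with $d_0=6$, with constants independent of $q_0$ and $\epsilon$.
\end{lemma}

\begin{proof}
Let $\|\psi\|_6\le1$, and let $a,b,c$ be the coefficients of $\cL=\cL[v_*+\psi]$. Put
\[
\cH[z,z]=\ip{bDz}{Dz}_Z+\ip{cz}z,\qquad\tau=w'(q),\qquad u=\partial_tv_*=\sigma\tau .
\]
We have $\tau_t=\sigma w''$, $\partial_t^jv_*=O(\sigma)$ for $j\ge1$, and $\|\partial_t^j\psi\|_\cB\le\omega^{j-6}$ for $j\le3$. Hence
\begin{equation}\label{rates}
\|(a_t,b_t,c_t,\tau_t)\|_\infty\lesssim\sigma .
\end{equation}
Also $\cL[v_*]u=\partial_t\cN(v_*)$ vanishes to infinite order in $\ell$. So $e\equiv\cL u$ satisfies $\|e\|_\infty\lesssim\omega^{-4}$.

As $q_0$ and $\ell(q_0)$ tend to zero, $(b,c,a\tau)\to(\Gamma,-4g,\phi)$ uniformly. The form of $L$ is coercive on the orthogonal complement of $\phi$. Therefore $\cH[z,z]\approx\|z\|_Y^2$ whenever $\ip{a\tau}z=0$.

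Let $\cL h=f$, with $h$ vanishing in the past. We decompose
\[
h=\beta(t)u+z,\qquad\ip{a\tau}z=0,
\]
and we introduce
\[
\eta=h_t-\beta u_t=\beta_tu+z_t,\qquad\cE=\ip{a\eta}\eta+\cH[z,z]\approx\|\eta\|_X^2+\|z\|_Y^2 .
\]
Differentiating the orthogonality condition gives
\begin{equation}\label{bt}
\ip{a\tau}\eta=\beta_t\sigma\ip{a\tau}\tau-\ip{(a\tau)_t}z,\qquad\text{so that}\quad\sigma|\beta_t|\lesssim\cE^{1/2}.
\end{equation}
In these variables the equation becomes
\[
(a\eta)_t+\beta_t\,au_t+D^*(bDz)+cz=f-\beta e .
\]
We test it with $\eta=\beta_tu+z_t$ and use $\cH[z,u]=\ip{e-(au_t)_t}z$. The result is
\begin{equation}\label{identity}
\tfrac12\cE'=-\tfrac12\ip{a_t\eta}\eta+\tfrac12\cH_t[z,z]-\beta_t\ip{au_t}\eta+\beta_t\ip{(au_t)_t-e}z+\ip{f-\beta e}\eta .
\end{equation}

By \eqref{rates}, the first two terms on the right are $O(\sigma\cE)$. For the third, we insert $u_t=\sigma_t\tau+\sigma\tau_t$ and \eqref{bt}:
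\[
-\beta_t\ip{au_t}\eta=-\beta_t^2\sigma\sigma_t\ip{a\tau}\tau+\beta_t\sigma_t\ip{(a\tau)_t}z-\beta_t\sigma\ip{a\tau_t}\eta .
\]
The last two terms here are $O(\sigma\cE)$. The first has size $(|\sigma_t|/\sigma)\cE$, and $|\sigma_t|/\sigma$ is not integrable in case (A). However, the lower bound on $\sigma_t$ in \eqref{sign} shows that this term is at most $C\sigma\cE$.

For the fourth term of \eqref{identity}, note that $\sigma\tau_t=2\Theta w''$, so that
\[
(au_t)_t=\sigma_{tt}\,a\tau+\sigma_t(a\tau)_t+(2a\Theta w'')_t .
\]
The first summand is orthogonal to $z$. The other two are $O(\sigma\ell^2)=O(\sigma^2)$, since $\Theta w''\in S^3$. As $e=O(\sigma^2)$ as well, the fourth term is $O(|\beta_t|\sigma^2\cE^{1/2})=O(\sigma\cE)$. Altogether,
\[
\cE'\le C\sigma\cE+C\big(\|f\|_X+\omega^{-4}|\beta|\big)\cE^{1/2}.
\]
Since $\int_I\sigma\,dt=q_0$, Gronwall's inequality gives
\[
\cE(t)^{1/2}\lesssim\int_{t_-}^t\big(\|f\|_X+\omega^{-4}|\beta|\big).
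\]

Let $m\ge0$ and $Q=\sup_I\omega^{m+2}\cE^{1/2}$, which is finite because $h$ vanishes in the past. By \eqref{bt} and $\sigma^{-1}\lesssim\omega$, we have $|\beta|\lesssim Q\omega^{-m}$. Hence
\[
Q\lesssim\sup_I\omega^{m+3}\|f\|_X+Q/\omega(t_+),
\]
with a constant independent of $m$. The last term is absorbed when $\ell(q_0)$ is small. Finally, $\|h_t\|_X+\|h\|_Y\lesssim|\beta|+\cE^{1/2}\lesssim Q\omega^{-m}$.
\end{proof}

We can now finish the instability proofs.

\begin{proof}[Proof of the second part of Theorem \ref{ancient}]
The hypothesis is case (A). For small $q_0$, Proposition \ref{shadow} gives a smooth solution $v=v_*+\psi$ on $(-\infty,t_+]$. All time derivatives of $\psi$ are $O(\ell^m)$ for every $m$. So $v$ emanates from the star. Since $\ell\lesssim q$, we have $v=q(t)\phi+O(q(t)^2)$ in $\cB$. Its central density is therefore $\mu-3\mu\phi(0)q+O(q^2)$, which lies on the same side of $\mu$ as $\mu(q)$.

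If $M-M(\mu)$ vanishes to order $k$, then $k\ge2$ by Lemma \ref{spec}, and \eqref{UM} gives $-U\approx q^{k+1}$. Hence $q_t\approx q^{(k+1)/2}$, and $q\approx|t|^{-2/(k-1)}$.
\end{proof}

\begin{proof}[Proof of the first part of Theorem \ref{main}]
If $n^u(\mu)>0$, or in case (A), a solution emanates from the star, and so the star is unstable.

In case (B), fix a small $q_0$ and let $\epsilon\to0$. Then $\omega=\epsilon^{-4/3}\to\infty$. Proposition \ref{shadow} gives functions $v=v_*+\psi$, with bounds on $\|\psi\|_k$ that are uniform in $\epsilon$. They solve \eqref{eq} on $[1,t_+]$, where $t_+\approx q_0/\epsilon$. Since $q(1)=O(\epsilon)$, we have $\|\partial_t^jv(1)\|_\cB\to0$ for every $j$. On the other hand,
\[
\|v(t_+)\|_X\ge\ip{v(t_+)}\phi\to q_0 .
\]
Thus the star is unstable in this case too.
\end{proof}

\section{Nonlinear stability}\label{S6}

It remains to prove the second part of Theorem \ref{main}. Let $n^u(\mu)=0$ and fix $\Lambda\ge2$. We call $v\in Y$ admissible if $\Lambda^{-1}\le1+Dv\le\Lambda$. In that case $\Lambda^{-1}\le1+3v\le\Lambda$ as well.

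If $L$ has a kernel, we write $q=\ip v\phi$ and $z=v-\bar v(q)$, so that $\ip z\phi=0$. If $L>0$, we put $q=0$, $\bar v=0$, $U=0$ and $z=v$.

\begin{lemma}\label{coercive}
There are $r_0,c_0>0$ such that $V(v)\ge U(q)+c_0\|z\|_Y^2$ for every admissible $v$ with $\|v\|_X\le r_0$.
\end{lemma}

\begin{proof}
Since $\ip{\cG(\bar v)}z=0$, Taylor's formula gives
\[
2\big(V(v)-U(q)\big)=\ip{\hat bDz}{Dz}_Z-\ip{\hat cz}z ,
\]
where
\[
\hat b=2\int_0^1(1-s)\,\fp_s(D\bar v+sDz)\,ds,\qquad\hat c=-2g\int_0^1(1-s)\,a'(\bar v+sz)\,ds .
\]
Both $\hat b$ and $\hat c$ lie between positive constants that depend on $\Lambda$.

Suppose that the lemma fails. Then there are admissible $v_n\to0$ in $X$ with $V(v_n)-U(q_n)<\|z_n\|_Y^2/n$. The formula above gives $\|z_n\|_Y\lesssim\|z_n\|_X\to0$. Along a subsequence, $\hat b_n\to\Gamma$ and $\hat c_n\to4g$ boundedly almost everywhere.

Along a further subsequence, $y_n=z_n/\|z_n\|_X$ converges weakly in $Y$ and strongly in $X$. Its limit $y$ is nonzero and orthogonal to $\ker L$. Moreover $\hat b_n^{1/2}Dy_n$ converges weakly to $\Gamma^{1/2}Dy$ in $Z$. Lower semicontinuity gives $\ip{Ly}y\le0$, which is impossible.
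\end{proof}

\begin{proof}[Proof of the second part of Theorem \ref{main}]
Suppose first that $L$ has a kernel. By the hypotheses and \eqref{UM}, $qU'(q)\ge0$ near $0$, and $U'$ does not vanish identically on any one-sided neighborhood of $0$. So $U(q)>0$ for small $q\ne0$.

Hence, whether or not $L$ has a kernel, Lemma \ref{coercive} gives the following after $r_0$ is decreased. On admissible $v$ with $\|v\|_X\le r_0$ we have $V\ge0$, and $V(v)\to0$ forces $\|v\|_Y\to0$. In particular $V$ has a positive lower bound on the admissible $v$ with $\|v\|_X=r_0$.

A $\Lambda$-admissible motion with data of size $\delta$ satisfies $H(t)\le H(0)\lesssim\delta^2$. It is continuous in $X$, so for small $\delta$ it never reaches $\|v\|_X=r_0$. Therefore $V(v(t))+\|v_t(t)\|_X^2\lesssim\delta^2$ at all times, and the star is stable.

Finally, if $P$ is real analytic, then so is $M$. In that case $M-M(\mu)$ changes sign only finitely often near $\mu$, and $M$ increases through $\mu$ exactly when it is strictly increasing near $\mu$. This gives the last statement of the theorem.
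\end{proof}

\begin{thebibliography}{99}

\bibitem{Ch} S. Chandrasekhar, \emph{An Introduction to the Study of Stellar Structure}, University of Chicago Press, 1939.

\bibitem{CCL} M. Cheng, X. Cheng, Z. Lin, Expanding solutions near unstable Lane-Emden stars, arXiv:2305.10218.

\bibitem{CLW} M. Cheng, Z. Lin, Y. Wang, Turning point principle for stability of viscous gaseous stars, arXiv:2301.07328.

\bibitem{DLYY} Y. Deng, T.-P. Liu, T. Yang, Z.-A. Yao, Solutions of Euler-Poisson equations for gaseous stars, \emph{Arch. Ration. Mech. Anal.} 164 (2002), 261--285.

\bibitem{GW} P. Goldreich, S. Weber, Homologously collapsing stellar cores, \emph{Astrophys. J.} 238 (1980), 991--997.

\bibitem{Gr} E. Grenier, On the nonlinear instability of Euler and Prandtl equations, \emph{Comm. Pure Appl. Math.} 53 (2000), 1067--1091.

\bibitem{GL} X. Gu, Z. Lei, Local well-posedness of the three dimensional compressible Euler-Poisson equations with physical vacuum, \emph{J. Math. Pures Appl.} 105 (2016), 662--723.

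\bibitem{J0} J. Jang, Nonlinear instability in gravitational Euler-Poisson systems for $\gamma=6/5$, \emph{Arch. Ration. Mech. Anal.} 188 (2008), 265--307.

\bibitem{J} J. Jang, Nonlinear instability theory of Lane-Emden stars, \emph{Comm. Pure Appl. Math.} 67 (2014), 1418--1465; arXiv:1211.2463.

\bibitem{KF} V. V. Kozlov, S. D. Furta, \emph{Asymptotic Solutions of Strongly Nonlinear Systems of Differential Equations}, Springer, 2013.

\bibitem{Lin} S.-S. Lin, Stability of gaseous stars in spherically symmetric motions, \emph{SIAM J. Math. Anal.} 28 (1997), 539--569.

\bibitem{LWZ} Z. Lin, Y. Wang, H. Zhu, Nonlinear stability of non-rotating gaseous stars, arXiv:2305.07088.

\bibitem{LW} Z. Lin, X. Wu, On the nonlinear instability of nonrotating stars, arXiv:2608.08335.

\bibitem{LZ} Z. Lin, C. Zeng, Separable Hamiltonian PDEs and turning point principle for stability of gaseous stars, \emph{Comm. Pure Appl. Math.} 75 (2022), 2511--2572; arXiv:2005.00973.

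\bibitem{LXZ} T. Luo, Z. Xin, H. Zeng, Well-posedness for the motion of physical vacuum of the three-dimensional compressible Euler equations with or without self-gravitation, \emph{Arch. Ration. Mech. Anal.} 213 (2014), 763--831.

\bibitem{Ma} T. Makino, On spherically symmetric motions of a gaseous star governed by the Euler-Poisson equations, \emph{Osaka J. Math.} 52 (2015), 545--580.

\bibitem{Rein} G. Rein, Non-linear stability of gaseous stars, \emph{Arch. Ration. Mech. Anal.} 168 (2003), 115--130.

\bibitem{SR} X. Saint Raymond, A simple Nash-Moser implicit function theorem, \emph{Enseign. Math.} 35 (1989), 217--226.

\bibitem{SZ} J. Shatah, C. Zeng, Invariant manifolds for capillary waves and a class of quasilinear PDEs, arXiv:2602.17844.

\bibitem{St} E. M. Stein, \emph{Singular Integrals and Differentiability Properties of Functions}, Princeton University Press, 1970.

\end{thebibliography}

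\end{document}
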